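\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\ccc}{\mathbb{C}}
\newcommand{\rrr}{\mathbb{R}}
\newcommand{\js}{\mathcal{Z}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notn}{Notation}
\newtheorem{remark}[thm]{Remark}

\title[Tautological sections and Jiang--Su absorption]{Tautological sections and Jiang--Su absorption for tensor powers and central sequence algebras without characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the infinite tensor power of a unital $C^*$-algebra without characters contains the Jiang--Su algebra $\js$, and that a separable unital $C^*$-algebra absorbs $\js$ if and only if its central sequence algebra has no characters. This answers questions of Dadarlat--Toms and of Kirchberg--R{\o}rdam, and implies that every finite group action on a separable unital $\js$-stable algebra is equivariantly $\js$-stable. The proof begins by treating matrix entries as sections of tautological bundles and arranging that they have no common zero.
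\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a separable unital $C^*$-algebra, let $\omega$ be a free ultrafilter on $\mathbb{N}$, and let
\[
F(A)=A_\omega\cap A'
\]
be the commutant of $A$ in its norm ultrapower. Let $\js$ be the Jiang--Su algebra \cite{js}, a simple inductive limit of dimension drop algebras such as
\[
Z_{2,3}=\{f\in C([0,1],M_2\otimes M_3)\mid f(0)\in M_2\otimes 1,\ f(1)\in 1\otimes M_3\}.
\]
The algebra $A$ is \emph{$\js$-stable} if $A\cong A\otimes\js$. A \emph{character} is a unital homomorphism to $\ccc$; neither $\js$ nor $Z_{2,3}$ has one. Throughout, homomorphisms preserve adjoints, representations are unital and nonzero, and tensor products of $C^*$-algebras are maximal unless we say otherwise.

The von Neumann algebraic model for $\js$-stability is absorption of the hyperfinite $\mathrm{II}_1$ factor $\mathcal{R}$. Both properties can be read off from central sequences:

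\begin{thm}[\cite{mcduff}]\label{mcduff}
A $\mathrm{II}_1$ factor with separable predual absorbs $\mathcal{R}$ if and only if its tracial central sequence algebra is not commutative.
\end{thm}

\begin{thm}[\cite{kirchberg,tw}]\label{criterion}
A separable unital $C^*$-algebra $A$ is $\js$-stable if and only if $\js$ embeds unitally in $F(A)$.
\end{thm}

Theorem \ref{mcduff} produces $\mathcal{R}$ from noncommutativity alone, whereas Theorem \ref{criterion} requires a copy of $\js$ to be given. One way of producing such a copy is the following.

\begin{thm}[\cite{dt}]\label{dt}
If the infinite minimal tensor power of a separable unital $C^*$-algebra contains unitally a subhomogeneous algebra without characters, then it is $\js$-stable. In particular $\js$ embeds unitally in $Z_{2,3}^{\otimes\infty}$.
\end{thm}

Dadarlat and Toms \cite{dt} asked whether $\js$ embeds in the infinite tensor power of \emph{every} unital $C^*$-algebra without characters. Kirchberg and R{\o}rdam \cite{kr} asked whether $A$ must be $\js$-stable when $F(A)$ has no characters. They related the two questions, proved that such an $A$ has the strong corona factorization property, and obtained more regularity from stronger divisibility assumptions on $F(A)$. Robert and Tikuisis \cite{rt} showed that an algebra of finite nuclear dimension is $\js$-stable when $F(A)$ contains two full orthogonal elements. The recent preprints \cite{oa1,oa2} announce $\js$-stability for separable nuclear algebras that are pure, or that have finite nuclear dimension and no elementary subquotients.\footnote{We do not use these preprints, and know them only through their abstracts. In view of \cite{rt}, the methods of \cite{oa2} may overlap with Proposition \ref{squarezero} below.}

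We answer both questions affirmatively, with no assumption of nuclearity, simplicity or comparison.

\begin{thm}\label{main}
For a unital $C^*$-algebra $D$ the following are equivalent.
\begin{enumerate}
\item $D$ has no characters.
\item For some $k$ there is a unital homomorphism $Z_{2,3}\to D^{\otimes k}$.
\item $\js$ embeds unitally in $D^{\otimes\infty}$.
\end{enumerate}
If these hold and $D$ is separable, then both the maximal and the minimal infinite tensor powers of $D$ are $\js$-stable.
\end{thm}

\begin{thm}\label{central}
A separable unital $C^*$-algebra $A$ is $\js$-stable if and only if $F(A)$ has no characters. More generally, an action $\alpha$ of a countable group $G$ on $A$ is cocycle conjugate to $\alpha\otimes\mathrm{id}_\js$ if and only if the fixed point algebra $F(A)^G$ has no characters.
\end{thm}

For finite groups the condition on $F(A)^G$ turns out to follow from the condition on $F(A)$, and this leads to

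\begin{thm}\label{groups}
Let $\alpha$ be any action of a finite, or countable locally finite, group $G$ on a separable unital $\js$-stable $C^*$-algebra $A$. Then $\alpha$ is cocycle conjugate to $\alpha\otimes\mathrm{id}_\js$. In particular $A\rtimes_\alpha G$ is $\js$-stable.
\end{thm}

The earlier results of this kind known to us assume a property of Rokhlin type, as in \cite{hw}, or that $A$ is simple and nuclear, as in \cite{ms}.

Our first step resembles a device from the topology of moduli spaces, due to Weitsman \cite{weitsman} in rank two and to Gamse and Weitsman \cite{gw} in general. They consider tuples of unitary matrices which can never be simultaneously block diagonal. The $(i,j)$ entries of these matrices are sections of a tautological line bundle $L_{ij}$. The sections coming from an off-diagonal block therefore have no common zero, and so a product of Chern classes vanishes.

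Absence of characters is also a statement that certain off-diagonal entries cannot all vanish, and we illustrate its use in the simplest form. If $D$ has no characters, there are self-adjoint $a_1,\ldots,a_s\in D$ which are not all scalar in any representation (see Lemma \ref{nochar}). Given representations $\pi_1,\ldots,\pi_k$ of $D$, we can thus find unit vectors $\xi_i\perp\eta_i$ with
\[
v_i=\big(\langle\pi_i(a_1)\xi_i,\eta_i\rangle,\ldots,\langle\pi_i(a_s)\xi_i,\eta_i\rangle\big)\neq0,
\]
and hence a point of $(\mathbb{CP}^{s-1})^k$. Write $a^{(i)}$ for the copy of $a$ in the $i$th tensor factor, and put
\[
y=\sum_{i<j}\sum_{l=1}^s a_l^{(i)}a_l^{(j)}\in D^{\otimes k}.
\]
The inner products $\langle v_i,v_j\rangle$, for $i<j$, occur among the off-diagonal entries of $(\pi_1\otimes\cdots\otimes\pi_k)(y)$. They are sections of the line bundles $L_{ij}=L_i^*\otimes L_j$, where $L_i$ is the tautological bundle of the $i$th projective space. If $k>s$ these sections have no common zero, since $\ccc^s$ does not contain $k$ orthogonal lines. So the single element $y$ is scalar in no product representation. This is useful because functional calculus can be applied to one element, though not to a noncommuting tuple.

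\begin{defn}
An element of a unital $C^*$-algebra is \emph{full} if it is nonzero in every representation; it suffices to check irreducible ones. A self-adjoint element $y$ is \emph{nowhere scalar} if $y-t$ is full for all $t\in\rrr$. We write $r(D)$ for the least $r$ such that there are $x_1,\ldots,x_r\in D$ with $x_j^2=0$ and $\sum_j(x_j^*x_j+x_jx_j^*)$ invertible.
\end{defn}

The number $r(D)$ is finite exactly when $D$ has no characters. Using all the entries of $y$ reduces the number of factors to about $\log_4r(D)$, and the characteristic class argument of \cite{gw} shows that this is the correct rate:

\begin{thm}\label{count}
Let $k\geq1$. If $4^k\geq12k\,r(D)$, then $D^{\otimes k}$ contains a nowhere scalar element. On the other hand, there is a $D$ with $r(D)\leq4^k+1$ such that $D^{\otimes k}$ contains no nowhere scalar element and receives no unital homomorphism from $Z_{2,3}$.
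\end{thm}

\begin{remark}
Thus the $k$ in Theorem \ref{main} cannot be chosen independently of $D$. We do not claim a logarithmic upper bound for that $k$. Euler classes have served as obstructions in $C^*$-algebras since the work of Villadsen \cite{villadsen}; the uses closest to ours are in \cite{rr,eln}.
\end{remark}

The remaining steps are operator algebraic. A nowhere scalar element yields a full element of square zero (Proposition \ref{squarezero}). A pigeonhole argument over the tensor factors yields comparison up to the fixed constant $r(D)$ (Proposition \ref{comparison}). The plan of combining fullness with comparison, and of deriving comparison from a bounded number of order zero maps, is taken from \cite{kr,rt}. What we add is that both ingredients follow from the absence of characters.

\section{Geometric Preliminaries}

The first two lemmas are essentially known; for the first, compare \cite{rr}.

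\begin{lem}\label{nochar}
A unital $C^*$-algebra $D$ has no characters if and only if $r(D)<\infty$.
\end{lem}

\begin{proof}
A character vanishes on every element of square zero, so it forces $r(D)=\infty$. Suppose there are no characters. Let $\varphi$ be a pure state, with GNS representation $\pi$ and cyclic vector $\xi$, and choose a unit vector $\eta\perp\xi$. By Kadison's transitivity theorem there are $a\in D$ and $y=y^*\in D$ with $\pi(a)\xi=\eta$, $\pi(y)\xi=-\xi$ and $\pi(y)\eta=\eta$. Then $x=y_+ay_-$ satisfies $x^2=0$ and $\pi(x)\xi=\eta$, so $\varphi(x^*x)=1$.

The states vanishing on $x^*x$ for all $x$ of square zero therefore form a closed face containing no pure state, and this face is empty. By compactness there are $x_1,\ldots,x_r$ of square zero such that no state vanishes on $\sum_jx_j^*x_j$. This sum is then invertible.
\end{proof}

\begin{lem}\label{indep}
Let $\pi$ be an irreducible representation of $D_1\otimes\cdots\otimes D_k$ on $H$, with restrictions $\pi_i$ to the unital algebras $D_i$.
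\begin{enumerate}
\item Multiplication maps the algebraic tensor product of the $\pi_i(D_i)$ injectively into $B(H)$. In particular, an elementary tensor of full elements is full.
\item If $y_i\in D_i$ are self-adjoint and $t_i\in\spec\pi_i(y_i)$, then $\sum_it_i\in\spec\sum_i\pi_i(y_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
The centre of $\pi_i(D_i)''$ commutes with the image of $\pi$, so $\pi_i(D_i)''$ is a factor. For a factor $M$, multiplication is injective on the algebraic tensor product of $M$ and $M'$, by a theorem of Murray and von Neumann \cite[Proposition IV.4.20]{takesaki}. Applying this to one factor at a time gives (1). For (2), take continuous functions $f_i$ supported within $\ep$ of $t_i$, with $f_i(t_i)=1$. By (1) the product $\prod_if_i(\pi_i(y_i))$ is nonzero. A unit vector $\xi$ in its range satisfies $\|\sum_i(\pi_i(y_i)-t_i)\xi\|\leq k\ep$.
\end{proof}

\begin{prop}\label{upper}
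If $r=r(D)<\infty$ and $4^k\geq12kr$, where $k\geq 1$, then $D^{\otimes k}$ contains a nowhere scalar element.
\end{prop}

\begin{proof}
Take $x_1,\ldots,x_r$ as in the definition of $r(D)$. Let $V$ be the real span of $1$ and the elements $\operatorname{Re}x_j$, $\operatorname{Im}x_j$, $x_j^*x_j$, and put $d=\dim V\leq3r+1$. In any representation $\sigma$ of $D$, some $z=\sigma(x_j)$ is nonzero. Since $z^2=0$, the algebra $C^*(1,z)$ has a two-dimensional representation sending $z$ to a nonzero multiple of $e_{12}$. Hence $1,z,z^*,z^*z$ are linearly independent, and
\begin{equation}\label{four}
\dim\sigma(V)\geq4.
\end{equation}

Let $X$ be the set of subspaces $K\subset V$ of codimension $4$ with $1\notin K$. It is open in a Grassmannian, and $\dim X=4(d-4)\leq12(r-1)$. From the tautological quotient bundles we form the vector bundle $E\to X^k$ of rank $4^k-1$ with fibres
\[
E_{(K_1,\ldots,K_k)}=\big(V/K_1\otimes_\rrr\cdots\otimes_\rrr V/K_k\big)\big/\,\rrr(1\otimes\cdots\otimes1).
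\]
Each $y\in V^{\otimes k}$ defines a section $s_y$ of $E$, and these sections span every fibre. Therefore
\[
\{(p,y)\in X^k\times V^{\otimes k}\mid s_y(p)=0\}
\]
is a manifold of dimension at most $12k(r-1)+d^k-(4^k-1)<d^k$. Its projection to $V^{\otimes k}$ has measure zero. So we can choose $y$ for which $s_y$ has no zero.

Regard $y$ as a self-adjoint element of $D^{\otimes k}$, and suppose that $\pi(y)=t\in\rrr$ for an irreducible representation $\pi$. By \eqref{four}, each $V\cap\ker\pi_i$ is contained in some $K_i\in X$. Self-adjoint operators that are linearly independent over $\rrr$ remain so over $\ccc$. Lemma \ref{indep}(1) thus shows that $y-t$ maps to zero in $\bigotimes_iV/(V\cap\ker\pi_i)$. Then $s_y(K_1,\ldots,K_k)=0$, contrary to the choice of $y$.
\end{proof}

\begin{prop}\label{lower}
For every $k\geq1$ there is a $D$ with $r(D)\leq4^k+1$ such that $D^{\otimes k}$ has no nowhere scalar element.
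\end{prop}

\begin{proof}
Let $n=2^{2k-1}$, let $P,Q\in M_2$ be anticommuting self-adjoint unitaries, and let
\[
D=\{f\in C(S^n\times S^n,M_2)\mid f(-v,w)=Pf(v,w)P,\ f(v,-w)=Qf(v,w)Q\}.
\]
This is the algebra of sections of an $M_2$-bundle over $\mathbb{RP}^n\times\mathbb{RP}^n$. The base is a closed manifold of dimension $2n$, so it is covered by $2n+1$ open sets, each a disjoint union of contractible open sets. Trivialise the bundle over each, and take a subordinate partition of unity $(f_j)$. The elements $x_j=f_je_{12}$ show that $r(D)\leq2n+1=4^k+1$.

The self-adjoint matrices $1,P,Q,\sqrt{-1}PQ$ transform by the four characters of $(\mathbb{Z}/2)^2$. So a self-adjoint element of $D^{\otimes k}$ is a section of
\[
\bigoplus_{S\subset\{1,\ldots,2k\}}\lambda_S\longrightarrow(\mathbb{RP}^n)^{2k},\qquad\lambda_S=\bigotimes_{i\in S}\lambda_i,
\]
where the $\lambda_i$ are the tautological real line bundles and $\lambda_\emptyset$ consists of the scalars. If the element is nowhere scalar, its components in the $\lambda_S$ with $S\neq\emptyset$ have no common zero. As in \cite{gw}, with Stiefel--Whitney classes in place of Chern classes, the top class of the sum of these bundles then vanishes:
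\[
\prod_{S\neq\emptyset}\Big(\sum_{i\in S}t_i\Big)=0\quad\text{in}\quad\mathbb{F}_2[t_1,\ldots,t_{2k}]/(t_1^{n+1},\ldots,t_{2k}^{n+1}).
\]
But the lexicographically leading monomial of this product is $\prod_it_i^{2^{2k-i}}$, and all its exponents are at most $n$. So the product is nonzero.
\end{proof}

\begin{prop}\label{squarezero}
If $D$ has no characters, then some finite tensor power of $D$ contains a full element of square zero.
\end{prop}

\begin{proof}
By Lemma \ref{nochar} and Proposition \ref{upper}, some tensor power $B$ of $D$ contains a nowhere scalar element $y$, and we may assume $\|y\|\leq\frac12$. There is a $\delta>0$ such that $\spec\sigma(y)$ has diameter at least $\delta$ for every representation $\sigma$ of $B$. Otherwise there would be representations $\sigma_n$ and $t\in\rrr$ with $\|\sigma_n(y-t)\|\to0$. This is impossible, because fullness of $y-t$ lets us write $1$ as a finite sum $\sum_ia_i(y-t)a_i'$.

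Choose $l\geq10/\delta$ and put $s=y^{(1)}+\cdots+y^{(l)}\in B^{\otimes l}$. Let $\sigma$ be an irreducible representation of $B^{\otimes l}$, and let $p_i<q_i$ be the least and greatest points of $\spec\sigma_i(y)$. By Lemma \ref{indep}(2), the numbers
\[
q_1+\cdots+q_i+p_{i+1}+\cdots+p_l\qquad(0\leq i\leq l)
\]
lie in $\spec\sigma(s)$. They increase in steps of at most $1$ across an interval of length at least $10>3\pi$. So the sine function takes both signs on them. It follows that $(\sin s)_+$ and $(\sin s)_-$ are full, and they are orthogonal.

Let $r=r(D)$, with $x_1,\ldots,x_r$ as in its definition. Taking elementary tensors of $(\sin s)_\pm$, we obtain pairwise orthogonal full positive elements $b_1,\ldots,b_r$ in a tensor power $B'$ of $D$. The element
\[
x=\sum_{j=1}^rb_j\otimes x_j\in B'\otimes D
\]
has $x^2=\sum_jb_j^2\otimes x_j^2=0$. In an irreducible representation of $B'\otimes D$, some $1\otimes x_j$ is nonzero. By Lemma \ref{indep}(1), so is $b_j^2\otimes x_j=(b_j\otimes1)x$. Hence $x$ is full.
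\end{proof}

\section{Algebraic Preliminaries}

\begin{notn}
For positive matrices $a,b$ over a unital $C^*$-algebra, we write $[a]\leq[b]$ if $v_nbv_n^*\to a$ for some matrices $v_n$, and we put $[a]+[b]=[a\oplus b]$. An \emph{order zero map} is a completely positive contraction that preserves orthogonality.
\end{notn}

We use the following standard facts without comment. If $a\leq Cb$ for some $C>0$, then $[a]\leq[b]$. We have $[a+b]\leq[a]+[b]$, with equality when $ab=0$. If $[a]\leq[b]$ and $c\geq0$, then $[a\otimes c]\leq[b\otimes c]$. If $b\geq0$ is full, then $[1]\leq L[b]$ for some $L$, and $(b-\ep)_+$ is full for small $\ep$. Finally, for an order zero map $\Phi$ on $M_n$, a projection $p\in M_n$ and $\ep\geq0$, the structure theorem of \cite{wz} gives
\[
[(\Phi(p)-\ep)_+]=\rank(p)\,[(\Phi(e_{11})-\ep)_+].
\]

The next lemma is a continuous form of the Jordan--Wigner construction.

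\begin{lem}\label{fermions}
Let $x\in D$ be a contraction with $x^2=0$, and put $h=(x^*x+xx^*)^{1/2}$. Let $0<\ep<1$ and $1\leq m\leq k$. Let $g:[0,1]^k\to[0,1]$ be continuous, and suppose that every point of its closed support has at least $m$ coordinates greater than $\ep$. Then there is an order zero map $\Phi:M_{2^m}\to D^{\otimes k}$ with
\[
\Phi(1)=g(h^{(1)},\ldots,h^{(k)}).
\]
\end{lem}

\begin{proof}
The universal unital $C^*$-algebra generated by a contraction of square zero is
\[
C=\{f\in C([0,1],M_2)\mid f(0)\in\ccc1\},
\]
with $x(t)=te_{12}$ and $h(t)=t1$. So we may take $D=C$. Then $C^{\otimes k}$ is a subalgebra of $C([0,1]^k,M_2^{\otimes k})$ containing the scalar functions. Define $w,u\in C$ by
\[
w(t)=(t-\ep)_+e_{12},\qquad u(t)=\operatorname{Diag}\big(1,e^{\pi\sqrt{-1}\min(t/\ep,1)}\big).
\]
The unitary $u$ equals $\operatorname{Diag}(1,-1)$ wherever $w\neq0$, so both $u$ and $u^*$ anticommute with $w$. The elements $c_i=u^{(1)}\cdots u^{(i-1)}w^{(i)}$ therefore satisfy
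\[
c_ic_j+c_jc_i=0,\qquad c_ic_j^*+c_j^*c_i=\delta_{ij}(t_i-\ep)_+^2.
\]

Choose $v_1,\ldots,v_k\in\rrr^m$ such that any $m$ of them are linearly independent. The matrix
\[
\Gamma(t)=\sum_{i=1}^k(t_i-\ep)_+^2\,v_iv_i^T
\]
is positive definite on the support $K$ of $g$. In the algebra $C^{\otimes k}|_K$ of restrictions to $K$, put
\[
a_p=\sum_{i=1}^k(\Gamma^{-1/2}v_i)_p\,c_i\qquad(1\leq p\leq m).
\]
Then $a_pa_q+a_qa_p=0$ and $a_pa_q^*+a_q^*a_p=(\Gamma^{-1/2}\Gamma\Gamma^{-1/2})_{pq}=\delta_{pq}$. These are the canonical anticommutation relations, so they define a unital homomorphism $\rho:M_{2^m}\to C^{\otimes k}|_K$. Let $\Phi(z)$ be the product of $g$ with any lift of $\rho(z)$ to $C^{\otimes k}$. It equals $g\rho(z)$ on $K$ and vanishes elsewhere. Hence $\Phi$ is a well-defined order zero map, and $\Phi(1)=g$.
\end{proof}

In the following proposition it is essential that the constant $r$ does not depend on $N$.

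\begin{prop}\label{comparison}
Let $r=r(D)<\infty$. Let $a,b$ be positive elements of a unital $C^*$-algebra $B$, and suppose $N[a]\leq N[b]$ for some $N=2^m$ with $m\geq1$. Then, for some $k$,
\[
[a\otimes1]\leq r[b\otimes1]\quad\text{in }B\otimes D^{\otimes k}.
\]
\end{prop}

\begin{proof}
Take contractions $x_1,\ldots,x_r$ as in the definition of $r(D)$, and put $h_j=(x_j^*x_j+x_jx_j^*)^{1/2}$. Since $h_j\geq h_j^2$, we have $\sum_jh_j\geq4r\ep$ for some $\ep\in(0,\frac14]$. Choose $k\geq m/\ep$, and let
\[
g(t)=\Big(\frac{t_1+\cdots+t_k}{k}-3\ep\Big)_+.
\]
If fewer than $m$ coordinates of $t$ exceed $\ep$, their average is at most $m/k+\ep\leq2\ep$, so $t$ lies outside the support of $g$. Lemma \ref{fermions} thus provides order zero maps $\Phi_j:M_N\to D^{\otimes k}$ with
\[
\Phi_j(1)=\Big(\frac1k\sum_ih_j^{(i)}-3\ep\Big)_+\geq\frac1k\sum_ih_j^{(i)}-3\ep.
\]
Summing over $j$ gives $\sum_j\Phi_j(1)\geq r\ep$. With $e_j=\Phi_j(e_{11})$ we therefore have $[1]\leq\sum_jN[e_j]$, and also $N[e_j]\leq[1]$ for each $j$. Hence
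\[
[a\otimes1]\leq\sum_{j=1}^rN[a\otimes e_j]\leq\sum_{j=1}^rN[b\otimes e_j]\leq r[b\otimes1].\qedhere
\]
\end{proof}

A group acting on $B$ acts diagonally on the tensor powers of $B$. For a finite group, we again use off-diagonal entries that cannot all vanish.

\begin{lem}\label{fixed}
Let $\beta$ be an action of a finite group $G$ on a unital $C^*$-algebra $B$ without characters. Then $(B^{\otimes\infty})^G$ has no characters.
\end{lem}

\begin{proof}
Suppose it has one, and extend it to a pure state $\psi$ of $B^{\otimes\infty}$. Define a state of $B$ by $\varphi(b)=\lim_{i\to\omega}\psi(b^{(i)})$. In the GNS representation of $\psi$, the weak limit of $b^{(i)}$ along $\omega$ commutes with $B^{\otimes\infty}$, so it is the scalar $\varphi(b)$. Consequently
\[
\lim_{i_1\to\omega}\cdots\lim_{i_m\to\omega}\psi\big(b_1^{(i_1)}\cdots b_m^{(i_m)}\big)=\varphi(b_1)\cdots\varphi(b_m).
\]
So $\varphi^{\otimes m}$ is a weak$^*$ limit of states $\psi\circ\iota$, where $\iota:B^{\otimes m}\to B^{\otimes\infty}$ is an equivariant unital homomorphism. Each of these is multiplicative on $(B^{\otimes m})^G$, and hence so is $\varphi^{\otimes m}$.

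Let $\pi$ be the GNS representation of $\varphi$, with cyclic vector $\xi$. For $z\in(B^{\otimes m})^G$, the equality $\varphi^{\otimes m}(z^*z)=|\varphi^{\otimes m}(z)|^2$ says that $\xi^{\otimes m}$ is an eigenvector of $\pi^{\otimes m}(z)$. Since $B$ has no characters, there are $b\in B$ and $\eta\perp\xi$ with $\langle\pi(b)\xi,\eta\rangle\neq0$. Put $\zeta_g=\langle\pi(\beta_g(b))\xi,\eta\rangle$ and take $z=\sum_g\beta_g(b)^{\otimes m}$. Then
\[
\sum_{g\in G}\zeta_g^m=\langle\pi^{\otimes m}(z)\xi^{\otimes m},\eta^{\otimes m}\rangle=0\qquad\text{for all }m\geq1.
\]
By Newton's identities, the only common zero of the power sums is the origin. So all $\zeta_g$ vanish, contrary to the choice of $b$ and $\eta$.
\end{proof}

The last lemma is the usual reindexing argument; for the trivial group it is in \cite{kirchberg}.

\begin{lem}\label{reindex}
Let a countable group $G$ act on a separable unital $C^*$-algebra $A$, and let $B\subset F(A)$ be a separable invariant $C^*$-subalgebra containing the unit. Then there is an equivariant unital homomorphism $B^{\otimes\infty}\to F(A)$.
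\end{lem}

\begin{proof}
By induction and the universal property of the maximal tensor product, it suffices to find an equivariant unital homomorphism $B\to F(A)$ whose image commutes with a given countable set $S\subset F(A)$. Let $B_0\subset B$ be a countable dense invariant unital $*$-subalgebra over $\mathbb{Q}(\sqrt{-1})$. Represent each $b\in B_0$ and each $s\in S$ by sequences $(b_n)$ and $(s_n)$ in $A$, with $\|b_n\|\leq\|b\|$.

Countably many identities express that $b\mapsto b_n$ is unital, respects the $*$-algebra operations and the action, and commutes with a countable dense subset of $A$. Each holds in the limit $n\to\omega$. So does $b_ns_m=s_mb_n$, for fixed $m$. Choose $n(m)$ so that the first $m$ identities hold to within $1/m$ at $n=n(m)$, and so that $\|b_{n(m)}s_m-s_mb_{n(m)}\|<1/m$ for the first $m$ elements of $B_0$ and of $S$. The map $b\mapsto(b_{n(m)})_m$ is contractive on $B_0$, and it extends to the required homomorphism.
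\end{proof}

\section{Proof of the main theorems}

Besides Theorems \ref{criterion} and \ref{dt}, we use two known criteria.

\begin{prop}[{\cite[Proposition 5.1]{rw}}]\label{rw}
Let $B$ be a unital $C^*$-algebra. Suppose there are an order zero map $\Psi:M_2\to B$ and $\ep>0$ with $[1-\Psi(1)]\leq[(\Psi(e_{11})-\ep)_+]$. Then there is a unital homomorphism $Z_{2,3}\to B$.
\end{prop}

\begin{thm}[\cite{szabo}]\label{szabo}
An action $\alpha$ of a countable group $G$ on a separable unital $C^*$-algebra $A$ is cocycle conjugate to $\alpha\otimes\mathrm{id}_\js$ if and only if $\js$ embeds unitally in $F(A)^G$.
\end{thm}

Theorem \ref{szabo} is usually stated with limits as $n\to\infty$ in place of limits along $\omega$. The two forms are equivalent, by choosing indices as in the proof of Lemma \ref{reindex}.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $D$ has no characters. Put $r=r(D)$, and fix $m\geq1$ with $2^{m-1}\geq r$. By Proposition \ref{squarezero}, some tensor power $B$ of $D$ contains a full contraction $x$ with $x^2=0$. Let $h=(x^*x+xx^*)^{1/2}$. Choose $\ep\in(0,\frac13)$ such that $b=(h-3\ep)_+$ is full, and then $L\in\mathbb{N}$ with $[1]\leq L[b]$. Let $N$ be a power of $2$ with
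\[
N\geq m2^mL^{m+1}.
\]

Put $k=mN$, and divide $\{1,\ldots,k\}$ into blocks $I_1,\ldots,I_m$ of size $N$. Let $f:[0,1]\to[0,1]$ be continuous, equal to $1$ on $[0,2\ep]$ and to $0$ on $[3\ep,1]$. Define functions on $[0,1]^k$ by
\[
f_p(t)=\prod_{i\in I_p}f(t_i),\qquad g=\prod_{p=1}^m(1-f_p).
\]
We use the same letters for the elements of $B^{\otimes k}$ obtained by substituting $h^{(i)}$ for $t_i$. A point of the support of $g$ has a coordinate at least $2\ep$ in each block. So Lemma \ref{fermions} gives an order zero map $\Phi:M_{2^m}\to B^{\otimes k}$ with $\Phi(1)=g$.

We first bound $1-g$ from above. For fixed $p$, the $N$ elements
\[
z_i=b^{(i)}\prod_{j\in I_p\setminus\{i\}}f(h)^{(j)}\qquad(i\in I_p)
\]
are pairwise orthogonal, since $bf(h)=0$. From $[f(h)]\leq[1]\leq L[b]$ we get $[f_p]\leq L[z_i]$ for each $i\in I_p$. Hence $N[f_p]\leq L[\sum_iz_i]\leq L[1]$. As $1-g\leq\sum_pf_p$, it follows that
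\begin{equation}\label{small}
N[1-g]\leq mL[1].
\end{equation}

Next we bound $e=(\Phi(e_{11})-\frac12)_+$ from below. Pick $i_p\in I_p$ for each $p$. We have $g(t)=1$ whenever all $t_{i_p}\geq3\ep$, so $b^{(i_1)}\cdots b^{(i_m)}\leq2(g-\frac12)_+$. Therefore
\begin{equation}\label{large}
[1]\leq L^m[b^{(i_1)}\cdots b^{(i_m)}]\leq L^m[(g-\tfrac12)_+]=2^mL^m[e].
\end{equation}

By \eqref{small}, \eqref{large} and the choice of $N$, we have $N[1-g]\leq N[e]$. Proposition \ref{comparison} now gives an $l$ such that
\[
[(1-g)\otimes1]\leq r[e\otimes1]\leq2^{m-1}[e\otimes1]\quad\text{in }B^{\otimes k}\otimes D^{\otimes l}.
\]
Define an order zero map on $M_2$ by $\Psi(z)=\Phi(z\otimes1_{2^{m-1}})\otimes1$. The last inequality reads
\[
[1-\Psi(1)]\leq[(\Psi(e_{11})-\tfrac12)_+].
\]
Since $B^{\otimes k}\otimes D^{\otimes l}$ is a finite tensor power of $D$, Proposition \ref{rw} shows that (1) implies (2).

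Given (2), there is a unital homomorphism $Z_{2,3}^{\otimes\infty}\to D^{\otimes\infty}$. By Theorem \ref{dt} we obtain a unital homomorphism $\js\to D^{\otimes\infty}$, which is injective because $\js$ is simple. This is (3). A character of $D$ would give a character of $D^{\otimes\infty}$, so (3) implies (1).

Finally, let $D$ be separable and satisfy (3), and let $A$ be its maximal or minimal infinite tensor power. In either case $A$ is a quotient of $D^{\otimes\infty}$, so it contains $\js$ unitally. Shifting this copy of $\js$ by $n$ tensor factors, for $n=1,2,\ldots$, defines a unital embedding $\js\to F(A)$. By Theorem \ref{criterion}, $A$ is $\js$-stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{central}]
By Theorems \ref{criterion} and \ref{szabo}, we must show that $\js$ embeds unitally in $F(A)^G$ if and only if $F(A)^G$ has no characters. One direction holds because $\js$ has no characters. Conversely, suppose $F(A)^G$ has none. By Lemma \ref{nochar}, it contains a finitely generated unital subalgebra $D$ without characters. The group acts trivially on $D$, so Lemma \ref{reindex} gives a unital homomorphism $D^{\otimes\infty}\to F(A)^G$. Compose it with the embedding $\js\to D^{\otimes\infty}$ of Theorem \ref{main}.
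\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
Suppose first that $G$ is finite. By Theorem \ref{criterion}, $F(A)$ contains a unital copy of $\js$. Its translates under $G$ generate a separable invariant subalgebra $B$ without characters. Lemma \ref{reindex} gives a unital homomorphism $(B^{\otimes\infty})^G\to F(A)^G$, so $F(A)^G$ has no characters by Lemma \ref{fixed}. Now apply Theorem \ref{central}.

If $G$ is the union of an increasing sequence of finite groups $G_m$, we have just shown that $\js$ embeds unitally in each $F(A)^{G_m}$. Choose indices $n(m)$ as in the proof of Lemma \ref{reindex}, using the $m$th embedding at stage $m$ and requiring approximate invariance under $G_m$. The result is a unital embedding $\js\to F(A)^G$, and Theorem \ref{szabo} applies. Cocycle conjugate actions have isomorphic crossed products, so $A\rtimes_\alpha G\cong(A\rtimes_\alpha G)\otimes\js$.
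\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
The statements about nowhere scalar elements are Propositions \ref{upper} and \ref{lower}. The element $t\mapsto(1-t)\,e_{11}\otimes1+t\,1\otimes e_{11}$ of $Z_{2,3}$ is scalar at no point of $[0,1]$, so it is nowhere scalar. The same is then true of its image under any unital homomorphism. Hence, for the algebra $D$ of Proposition \ref{lower}, there is no unital homomorphism $Z_{2,3}\to D^{\otimes k}$.
\end{proof}

\end{document}
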